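\documentclass[leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\CAT}{CAT}
\numberwithin{equation}{section}

\begin{document}

\title{On two-dimensional spaces of non-positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\kappa\le 0$. We prove that every compact two-dimensional length space of curvature at most $\kappa$ is a Gromov--Hausdorff limit of finite two-dimensional complexes that are homotopy equivalent to it, have faces of constant curvature $\kappa$, and satisfy the same curvature bound. The space need not be triangulable, and its geodesics need not be extendable. This confirms a conjecture of Lytchak and Stadler. The construction is equivariant. It shows that a finitely presented group acting properly on any two-dimensional $\CAT(\kappa)$ space acts properly and cocompactly on a two-dimensional $\CAT(\kappa)$ complex. Both results follow from a version of Reshetnyak's majorization theorem in which the closed curve is replaced by a graph.
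\end{abstract}

\maketitle

\section{Introduction}

A surface of curvature at most $\kappa$ in the sense of Alexandrov can be cut into small geodesic triangles. Replacing each triangle by its comparison triangle gives a nearby polyhedral surface with the same curvature bound. This method goes back to Alexandrov and Zalgaller \cite{AZ}. Chowdhury, Hu, Romney and Tsou \cite{CHRT} give a complete modern account, based on the triangulation theorem of \cite{CR}, and prove that such surfaces have bounded integral curvature and can be smoothed.

The two-dimensional spaces that occur in group theory are rarely surfaces, and for general two-dimensional spaces the method breaks down at its first step. An example of Kleiner shows that such a space need not be homeomorphic to a polyhedron, even when it is locally compact and geodesically complete; see \cite{LN22,NSY1}. Without geodesic completeness, a compact example can have infinite area and can branch on a dense set. On the other hand, much of what is known about non-positive curvature in dimension two has been proved only for complexes. The question is whether general spaces have any homotopy types, groups or finite configurations of distances that complexes do not have. We show that they do not.

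Throughout the paper, $\kappa\le0$. A \emph{$\kappa$-complex} is a locally finite simplicial complex of dimension at most two whose simplices are isometric to simplices of the model plane $M_\kappa^2$, with its length metric. A map is \emph{short} if it is $1$-Lipschitz. A metric space has \emph{dimension at most two} if all its compact subsets have covering dimension at most two.

\subsection{Polyhedral approximation}

Our first result is the following.

\begin{thm}\label{thm:approx}
Let $X$ be a compact length space of dimension at most two that is locally $\CAT(\kappa)$. For every $\varepsilon>0$ there are a finite, locally $\CAT(\kappa)$ $\kappa$-complex $P$ and a short homotopy equivalence $\pi\colon P\to X$ with $\varepsilon$-dense image such that
\[ d(p,q)\le d(\pi(p),\pi(q))+\varepsilon\qquad\text{for all }p,q\in P.\]
\end{thm}

In particular, every compact two-dimensional space of non-positive curvature is homotopy equivalent to a finite, two-dimensional, non-positively curved Euclidean complex. This was conjectured by Lytchak and Stadler \cite{LS}.

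Two approximation theorems beyond surfaces were known. Burago and Buyalo \cite{BB} treated spaces that are already homeomorphic to polyhedra, and approximated them by piecewise smooth metrics. Nagano, Shioya and Yamaguchi \cite{NSY1,NSY2} determined the local structure of locally compact, geodesically complete two-dimensional spaces, and approximated these by homotopy equivalent polyhedral spaces. Theorem~\ref{thm:approx} removes both hypotheses, and its proof uses neither theorem. Those works also allow $\kappa>0$, which we do not treat.

\subsection{Group actions}

We call an isometric action of a group $G$ \emph{proper} if $\{g\in G: d(x,gx)\le r\}$ is finite for every point $x$ and every $r$.

\begin{thm}\label{thm:group}
Let $G$ be a finitely presented group acting properly on a complete $\CAT(\kappa)$ space of dimension at most two. Then $G$ acts properly and cocompactly, by simplicial isometries, on a $\CAT(\kappa)$ $\kappa$-complex.
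\end{thm}

The given space need not be locally compact, and the given action may have torsion and parabolic elements. A group acting properly and cocompactly on a $\CAT(0)$ space is finitely presented. Thus the metric and the polyhedral definitions of a two-dimensional $\CAT(0)$ group agree, and likewise for $\CAT(-1)$. For cellular actions on complexes, Theorem~\ref{thm:group} is a known application of towers of coverings; see \cite[Chapter II.5]{BH} and \cite{HM}.

\begin{cor}\label{cor:group}
Let $G$ be as in Theorem~\ref{thm:group}.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $G$ is torsion-free, then it has a finite classifying space of dimension at most two.
\item Every subgroup of $G$ is virtually abelian or contains a free group of rank two.
\item If $\kappa<0$, then $G$ is hyperbolic.
\end{enumerate}
\end{cor}

Part (a) is the conclusion of the Eilenberg--Ganea conjecture for these groups. Parts (a) and (c) are immediate from the theorem. Part (b) follows from the Tits alternative of Osajda and Przytycki \cite{OP}, which applies to actions on two-dimensional $\CAT(0)$ complexes with cell stabilizers of bounded order.

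\subsection{Majorization of graphs}

Reshetnyak's theorem \cite{Res} says that a closed rectifiable curve in a $\CAT(\kappa)$ space is the length-preserving image of the boundary of a convex region of $M^2_\kappa$, under a short map of that region. Both theorems above come from an analogue for graphs. A \emph{geodesic graph} in a $\CAT(\kappa)$ space is a locally finite union of geodesic segments. Two segments meet in a connected set, so such a union is a locally finite graph with geodesic edges.

\begin{thm}\label{thm:major}
Let $G$ act properly on a complete $\CAT(\kappa)$ space $X$ of dimension at most two. Let $\Gamma\subset X$ be a connected invariant geodesic graph with finitely many orbits of edges, and suppose that $\pi_1(\Gamma)$ is normally generated by loops of length at most $\ell$. Then there is a $\CAT(\kappa)$ $\kappa$-complex $P$, with a proper cocompact action of $G$ by simplicial isometries, such that:
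\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Gamma$ embeds equivariantly as a subcomplex of $P$, preserving lengths;
\item the inclusion $\Gamma\subset X$ extends to an equivariant short map $P\to X$;
\item every point of $P$ is within distance $\ell$ of $\Gamma$.
\end{enumerate}
\end{thm}

Take $G$ trivial, and let $\Gamma$ consist of all segments between the points of a finite set. It follows that \emph{every finite subset of a two-dimensional $\CAT(\kappa)$ space embeds isometrically in a finite $\CAT(\kappa)$ $\kappa$-complex}.

The proof has two parts. In the first we replace $X$ by a geodesically complete space. We fill the short loops of $\Gamma$ by minimal sets. These sets may touch and create new loops, and filling those in turn need not terminate. We separate them instead, by passing to branched covers until no distance can be increased. In the second part we cover the non-manifold set by cones over finite trees, without trying to triangulate it. A homotopy argument shows that these cones can be replaced by unions of comparison triangles with no loss in the curvature bound.

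Several ingredients are borrowed. The behavior of curvature under branched covers is due to Gromov \cite{Gro} and Allcock \cite{All}, and our use of them is a metric form of the tower argument. Extremal pseudometrics appear in \cite{PS}. Our minimal fillings play the role of the supports of cycles in \cite{BKS,LS}. Surgery near the singular set is also the strategy of \cite{NSY2}. We rely throughout on the structure theory of Lytchak and Nagano \cite{LN19,LN22}.

\subsection{Outline of the paper}

Section~\ref{sec:background} contains background, and Section~\ref{sec:gc} collects facts about geodesically complete spaces. Sections~\ref{sec:unfold} and~\ref{sec:cones} carry out the two parts of the argument. The theorems are deduced in Section~\ref{sec:proofs}.

\section{Background}\label{sec:background}

\subsection{$\CAT(\kappa)$ spaces and complexes}

Our general reference is \cite{BH}. All $\CAT(\kappa)$ spaces are complete unless we say otherwise. We write $\Sigma_x$ for the space of directions at $x$, and $\theta_x(z)\in\Sigma_x$ for the direction of the segment $[xz]$. The map $\theta_x\colon X\setminus\{x\}\to\Sigma_x$ is a homotopy equivalence, and so is its restriction to any punctured ball about $x$ \cite{Kra}. Our notion of dimension agrees with Kleiner's geometric dimension \cite{Kle}. An ultralimit of $\CAT(\kappa)$ spaces of dimension at most two again has dimension at most two; this follows from the characterization of dimension by Jung's inequality in \cite{CL}.

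The \emph{geodesic cone} from a point $o$ over a compact set $F$ is the union of the segments $[oz]$, $z\in F$. It is compact and contractible. If $F$ is a finite geodesic graph, then by convexity of the distance the cone is a Lipschitz image of $F\times[0,1]$.

A $\kappa$-complex is locally $\CAT(\kappa)$ if and only if every embedded cycle in every vertex link has length at least $2\pi$ \cite[Chapter II.5]{BH}. This \emph{link condition} passes to subcomplexes. We will verify it with the next lemma, in which $\bar\angle_w(a,b)$ denotes the comparison angle in $M_\kappa^2$.

\begin{lemm}\label{lem:angle}
Let $a_0,a_1,\dots,a_m=a_0$ be the vertices of a closed geodesic polygon in a $\CAT(\kappa)$ space $X$. If the polygon avoids $w$ and is not contractible in $X\setminus\{w\}$, then $\sum_i\bar\angle_w(a_{i-1},a_i)\ge2\pi$.
\end{lemm}

\begin{proof}
By Alexandrov's lemma, inserting a vertex in an edge does not increase the sum; compare \cite[Section 4]{CHRT}. After a fine subdivision, the image of the polygon under $\theta_w$ is homotopic to the polygon in $\Sigma_w$ with vertices $\theta_w(a_i)$. The length of the latter is at most the sum of the comparison angles. In a $\CAT(1)$ space every loop of length less than $2\pi$ is contractible.
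\end{proof}

\subsection{Homology in dimension two}

All homology has coefficients in $\mathbb Z/2$. With these coefficients, \v Cech homology $\check H$ of compact metric pairs is exact, has Mayer--Vietoris sequences for closed covers, and commutes with decreasing intersections. A loop in a compact set $F$ \emph{bounds in $F$} if its class in $\check H_1(F)$ is zero.

\begin{lemm}\label{lem:mv}
Let $X$ be a $\CAT(\kappa)$ space of dimension at most two.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If a loop bounds in each of two compact sets $F,F'\subset X$, then it bounds in $F\cap F'$.
\item Let $A\subset X$ be a compact contractible absolute neighborhood retract, and let $y\in A$. A loop that is nonzero in $H_1(A\setminus\{y\})$ is nonzero in $H_1(X\setminus\{y\})$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $K$ be a geodesic cone over $F\cup F'$. Then $\check H_2(K)=0$, and $\check H_3(K,F\cup F')=0$ for dimension reasons. Hence $\check H_2(F\cup F')=0$, and (a) follows from the Mayer--Vietoris sequence.

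Suppose the loop in (b) is zero in $H_1(X\setminus\{y\})$. Then it bounds in a compact set $F'$ that omits $y$. It also bounds in $A$, and hence in $A\cap F'$. Since $A$ is an absolute neighborhood retract, the loop is null-homologous in every neighborhood of $A\cap F'$ in $A$. One such neighborhood is $A\setminus\{y\}$.
\end{proof}

\section{Preliminaries on geodesically complete spaces}\label{sec:gc}

If no punctured ball of a $\CAT(\kappa)$ space is contractible, then the space is geodesically complete \cite[Lemma 2.2]{LN22}. Suppose that a $\CAT(\kappa)$ space of dimension at most two is locally compact and has extendable geodesics near $y$. Then $\Sigma_y$ is compact, geodesically complete and at most one-dimensional \cite[Section 5]{LN19}. It is therefore a finite graph with no vertex of degree one and no cycle shorter than $2\pi$. Every direction is tangent to a geodesic. Moreover, the logarithm maps $B(y,r)$ onto the $r$-ball of the tangent cone, is short, and distorts distances by $o(r)$.

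In this section and in Section~\ref{sec:cones} we assume:
\begin{equation}\label{eq:standing}
\begin{gathered}
X\text{ is a proper, geodesically complete }\CAT(\kappa)\text{ space of dimension two,}\\
\text{and every }\Sigma_y\text{ contains a cycle.}
\end{gathered}
\end{equation}
Then $\Sigma_y$ has no isolated point. Indeed, rescaled balls about points approaching $y$ in such a direction would converge to an interval, although each has a short map onto a ball in a cone over a graph with a cycle. We call a point of $\Sigma_y$ \emph{regular} if it has degree two, and a \emph{branch point} otherwise. Let $M\subset X$ be the open set of points with a neighborhood homeomorphic to the plane, and let $S=X\setminus M$.

\subsection{Strainers}

Fix a sufficiently small absolute constant $\delta>0$. Below, ``nearly'' refers to an error that tends to zero with $\delta$. The following facts are from \cite[Sections 7--9, 11 and 13]{LN19}; see also the summary in \cite[Section 5]{LN22}.

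Every $x\in X$ has a radius $r_x>0$ such that $f=d(x,\cdot)$ is a $(1,\delta)$-strainer map on $B^*_x=B(x,r_x)\setminus\{x\}$. This means that for $y\in B_x^*$ and $v=\theta_y(x)$ there is $\bar v\in\Sigma_y$ with
\begin{equation}\label{eq:strain}
d(v,\xi)+d(\xi,\bar v)<\pi+\delta\qquad\text{for all }\xi\in\Sigma_y.
\end{equation}
A pair of distance functions that forms a $(2,O(\delta))$-strainer map is locally a homeomorphism onto an open planar set. It is nearly an isometry in the bi-Lipschitz sense, and it sends short geodesics to curves of nearly constant velocity. We call it a \emph{strainer chart}. We use the following consequences.

\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} Each level set of $f$ in $B_x^*$ is a finite graph that meets $S$ in a finite set. This holds because $(f,d(y,\cdot))$ is a strainer chart at all points of a punctured neighborhood of $y$ in its level set.
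\item\label{S2} Small balls in the level sets of $f$ are contractible, with a uniform radius when the centers lie in a compact subset of $B_x^*$. The map $f$ is a fibration on $B_x^*$, so $\theta_x$ restricts to a homotopy equivalence on each level set.
\item\label{S3} At $y\in M\cap B_x^*$, the function $f$ is a coordinate of a strainer chart. Indeed, $\Sigma_y$ is a circle, of length less than $2\pi+2\delta$ by \eqref{eq:strain}.
\item\label{S4} Let $D\subset\Sigma_y$ be a compact set of regular directions. There are $c,\rho>0$ such that, whenever $\theta_y(z)\in D$ and $r=d(y,z)\le\rho$, the ball $B(z,cr)$ lies in a strainer chart with $d(y,\cdot)$ as a coordinate. This is the stability of strainers under convergence to the tangent cone, which is flat near $D$.
\end{enumerate}

By \ref{S4}, the set $S$ approaches $y$ only in the directions of branch points.

\subsection{The singular set is transverse to level sets}

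We call $f$ \emph{steep} along a geodesic if its derivative is nearly $1$ throughout, or nearly $-1$ throughout.

\begin{lemm}\label{lem:steep}
Let $y\in B_x^*$ and $f=d(x,\cdot)$. There is $\rho>0$ such that $f$ is steep along every geodesic of length $\rho$ that leaves $y$ within angle $\delta$ of a branch point of $\Sigma_y$. Moreover, $f$ is strictly monotone along any geodesic contained in $S\cap B_x^*$.
\end{lemm}

\begin{proof}
Let $\xi$ be a branch point and suppose that $a=d(v,\xi)$ lies in $(\delta,\pi-\delta)$. Extend $[v\xi]$ along two different edges to geodesics of length $\pi$, ending at $u$ and $u'$. By \eqref{eq:strain}, $d(u,u')<2\delta$. The path from $u$ through $\xi$ to $u'$ is a local geodesic of length $2(\pi-a)\in(2\delta,2\pi-2\delta)$. Together with $[uu']$ it forms an essential loop shorter than $2\pi$, which is impossible.

Hence the derivative of $f$ is nearly $\pm1$ in all directions within $\delta$ of $\xi$. The difference quotients of $f$ at $y$ converge uniformly over all geodesics from $y$. Since $f$ is convex and geodesics extend, the first claim follows.

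At an inner point of a geodesic in $S$, both of its directions are branch points, and they make the angle $\pi$. By \eqref{eq:strain} they cannot both be close to $v$, nor both be almost antipodal to $v$. This gives the second claim.
\end{proof}

\section{Unfolding} \label{sec:unfold}

\subsection{Branched covers}

The following is a simple case of the results in \cite{Gro,All}. We include a proof because our spaces need not be locally compact.

\begin{lemm}\label{lem:branch}
Let $Y$ be a $\CAT(\kappa)$ space of dimension at most two, and let $E\subset Y$ meet each bounded set in a finite set. Let $\widetilde Y$ be the completion of the universal cover of a component of $Y\setminus E$. Then $\widetilde Y$ is $\CAT(\kappa)$ and has dimension at most two.
\end{lemm}

\begin{proof}
Let $B$ be a small ball about $p\in E$, and let $N$ be a component of the preimage of $B\setminus\{p\}$. For $a\in N$ let $\bar a$ be its projection and let $|a|=d(p,\bar a)$. Contracting a path toward $p$ shows that $d(a,b)\le|a|+|b|$ in the length metric of $N$. So the completion adds to $N$ exactly one point $\tilde p$ over $p$.

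Suppose that $d(a,b)<|a|+|b|$, and take a path $\sigma$ from $a$ to $b$ of length less than $|a|+|b|$. Its initial part up to $\sigma(t)$ has length less than $|a|+|\sigma(t)|$. Hence none of the segments from $\bar a$ to $\overline{\sigma(t)}$ passes through $p$. This family of segments lifts, so $[\bar a\bar b]$ lifts to a geodesic from $a$ to $b$. If $d(a,b)=|a|+|b|$, the radial path through $\tilde p$ is a geodesic. Any geodesic that avoids $\tilde p$ projects to a local geodesic, and hence to a geodesic. It follows that geodesics in $N\cup\{\tilde p\}$ exist and are unique.

A triangle that avoids $\tilde p$ projects to a triangle with the same sides and angles. So does a triangle with vertex $\tilde p$, unless its opposite side contains $\tilde p$, in which case it is degenerate. A triangle with $\tilde p$ on a side splits into two triangles with vertex $\tilde p$. By Alexandrov's lemma, all triangles satisfy angle comparison.

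Thus $\widetilde Y$ is locally $\CAT(\kappa)$. It is simply connected, since each added point cones off a connected open set, so the Cartan--Hadamard theorem applies. Off a discrete set $\widetilde Y$ is locally isometric to $Y$, so the dimension bound follows from the countable sum theorem.
\end{proof}

\subsection{Making an image convex}

\begin{prop}\label{prop:unfold}
Let $G$ act properly on a $\CAT(\kappa)$ space $X$ of dimension at most two, and cocompactly by isometries on a proper, simply connected length space $Z$. Every equivariant short map $u\colon Z\to X$ is a composition of equivariant short maps
\[Z\xrightarrow{\ \zeta\ }Y\longrightarrow X,\]
where $Y$ is a proper $\CAT(\kappa)$ space of dimension at most two and $\zeta$ is surjective.
\end{prop}

\begin{proof}
Consider all equivariant short maps $\zeta$ from $Z$ to $\CAT(\kappa)$ $G$-spaces $Y$ of dimension at most two that satisfy
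\[d(\zeta(a),\zeta(b))\ge d(u(a),u(b))\qquad\text{for all }a,b\in Z.\]
The map $u$ is one of them. Each induces a pseudometric on $Z$. Since $Z$ is separable, the supremum of a chain of these pseudometrics is the limit of an increasing sequence from the chain, and it is induced by the ultralimit of the corresponding maps. By Zorn's lemma we can choose $\zeta\colon Z\to Y$ with maximal pseudometric.

The displayed inequality shows that $G$ acts properly on $Y$, and that $K=\zeta(Z)$ is closed and proper. It suffices to prove that $K$ is convex, for then we may replace $Y$ by $K$.

Suppose that $\gamma=[\zeta(a)\zeta(b)]$ is not contained in $K$. Let $c$ be the loop formed by $\gamma$ and the image of a path from $a$ to $b$ in $Z$. Put $K'=K\cup G\gamma$. Outside $K$, this set is a locally finite graph. So some open arc of $\gamma$ is open in $K'$ and is traversed exactly once by $c$. Collapsing the complement of that arc shows that $c$ bounds in no compact subset of $K'$.

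The loop $c$ does bound in a geodesic cone. By continuity of \v Cech homology there is a minimal compact set $F$ in which it bounds. Choose $p\in F\setminus K'$. If $c$ were contractible in $Y\setminus\{p\}$, Lemma~\ref{lem:mv}(a) would give a smaller such set. Hence $c$ is essential in $Y\setminus Gp$.

Apply Lemma~\ref{lem:branch} to the component of $Y\setminus Gp$ that contains $K'$. As $Z$ is simply connected, $\zeta$ lifts to a short map $\tilde\zeta\colon Z\to\widetilde Y$. Each $g\in G$ has a unique lift $\tilde g$ with $\tilde g\tilde\zeta=\tilde\zeta g$, and these lifts define an isometric action. The projection to $Y$ is short, so the new pseudometric is at least the old one. By maximality they are equal. The geodesic from $\tilde\zeta(a)$ to $\tilde\zeta(b)$ therefore projects to $\gamma$. Then $c$ lifts to a closed loop in the universal cover, a contradiction.
\end{proof}

In particular, we recover a special case of the theorems of Ricks \cite{Ric} and Lytchak--Stadler \cite{LS} on subsets.

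\begin{cor}\label{cor:subset}
Let $X$ be a $\CAT(\kappa)$ space of dimension at most two. If $A\subset X$ is simply connected and is a Lipschitz image of a finite connected complex, then $A$ is a compact $\CAT(\kappa)$ space in its length metric.
\end{cor}

\begin{proof}
The length metric $d_A$ is compact, so it induces the given topology. Apply Proposition~\ref{prop:unfold} with $Z=(A,d_A)$ and $G$ trivial. We obtain a $\CAT(\kappa)$ metric on $A$ between $d$ and $d_A$. Being a length metric, it equals $d_A$.
\end{proof}

\subsection{Minimal fillings}

\begin{lemm}\label{lem:fill}
Let $C$ be a finite connected geodesic graph of total length at most $\ell$ in a $\CAT(\kappa)$ space $X$ of dimension at most two. There is a set $A$ with $C\subset A\subset X$ such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item in its length metric, $A$ is a compact $\CAT(\kappa)$ space of diameter at most $\ell$;
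\item $H_1(A\setminus\{y\})\ne0$ for every $y\in A\setminus C$;
\item if $X$ is a $\kappa$-complex and $C$ is a subcomplex, then $A$ is a subcomplex.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\mathcal A$ be the family of subsets containing $C$ that are compact $\CAT(\kappa)$ spaces in their length metrics. By Corollary~\ref{cor:subset}, it contains any geodesic cone over $C$.

We claim that chains in $\mathcal A$ have lower bounds. It is enough to consider a decreasing sequence $A_i$, with length metrics $d_i$. Put $d_\infty=\sup d_i$ on $\bigcap A_i$, and let $A_\infty$ be the set of points at finite $d_\infty$-distance from $C$. The $d_i$-geodesics between two points of $A_\infty$ subconverge to a $d_\infty$-geodesic, and the four-point comparison passes to the limit. So $A_\infty$ is a geodesic space satisfying the $\CAT(\kappa)$ inequality. A geodesic cone over $C$ in $A_\infty$ belongs to $\mathcal A$ by Corollary~\ref{cor:subset}, which proves the claim.

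Let $A$ be a minimal member of $\mathcal A$. For any $o\in A$, the geodesic cone from $o$ over $C$, formed in $A$, belongs to $\mathcal A$ and so equals $A$. Thus \emph{every geodesic of $A$ extends to a geodesic ending on $C$}. Extending in both directions gives (a).

Let $y\in A\setminus C$. The extension property joins every other point to the connected set $C$ while avoiding $y$. So $A\setminus\{y\}$ is connected, and hence so is the space of directions of $A$ at $y$. The latter is a finite graph with no vertex of degree one and with more than one point. It therefore contains a cycle, which gives (b).

For (c), suppose that $y\in A$ lies in an open triangle. By (b) and Lemma~\ref{lem:mv}(b), some loop in $A$ is nonzero in $H_1(X\setminus\{y\})$. It is then nonzero in $H_1(X\setminus\{y'\})$ for all $y'$ near $y$. Since $A$ is contractible, it contains these points. So $A$ contains each open triangle that it meets. If $y\in A\setminus C$ lies in an open edge, then (b) forces $A$ to contain an adjacent triangle, and hence the edge.
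\end{proof}

\subsection{Reduction to geodesically complete spaces}\label{sec:reduction}

Let $X$, $G$, $\Gamma$ and $\ell$ be as in Theorem~\ref{thm:major}. We may assume that $\Gamma$ has an edge and, after subdividing, that $G$ inverts no edge. There are finitely many orbits of edge loops of length at most $\ell$. Let $C_1,\dots,C_n$ be the images of representatives, and let $A_i\supset C_i$ be given by Lemma~\ref{lem:fill}. For every $g\in G$ and every $i$, attach a separate copy of $gA_i$ to $\Gamma$ along $gC_i$. Call the resulting length space $Z(\Gamma,X)$.

This space is proper, and it is simply connected by van Kampen's theorem. The group $G$ acts cocompactly on it, and the natural map to $X$ is equivariant and short. Every point of $Z(\Gamma,X)$ is within distance $\ell$ of $\Gamma$.

\begin{prop}\label{prop:reduce}
There is a space $\widehat X$ satisfying \eqref{eq:standing}, with a proper action of $G$ that is cocompact on its singular set $S$. The set $S$ contains an invariant copy of $\Gamma$ as a geodesic graph with the same edge lengths, and the identity of $\Gamma$ extends to an equivariant short map $\widehat X\to X$.
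\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:unfold} to $Z(\Gamma,X)\to X$ to get $Y$. The graph $\Gamma$ and each copy of an $A_i$ embed in $X$, and therefore in $Y$. The edges of $\Gamma$ are geodesics of the same length in $Y$.

Along each edge of $\Gamma$ attach two copies of the plane $M^2_\kappa$, identifying the edge with a segment in each. By Reshetnyak's gluing theorem, the result is a proper $\CAT(\kappa)$ space $\widehat X$ of dimension two. The action extends, and the nearest-point projection to $Y$ is equivariant and short. We have $\Gamma\subset S\subset Y$, so $S/G$ is compact.

Every $y\in\widehat X$ lies in an attached plane or in a copy of some $A_i\setminus C_i$. In both cases Lemma~\ref{lem:mv}(b) gives $H_1(\widehat X\setminus\{y\})\ne0$. Hence $\widehat X$ is geodesically complete, and $\Sigma_y$ contains a cycle.
\end{proof}

\section{Cone decompositions}\label{sec:cones}

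The goal of this section is the following statement.

\begin{prop}\label{prop:model}
Let $X$ satisfy \eqref{eq:standing}, and let $G$ act properly on $X$ and cocompactly on $S$. Let $\Gamma\subset S$ be a connected invariant geodesic graph. Then there are a complete, locally $\CAT(\kappa)$ $\kappa$-complex $Q$ with a simplicial isometric action of $G$, an equivariant short map $\pi\colon Q\to X$, and an equivariant length-preserving embedding $\iota$ of $\Gamma$ onto a subcomplex of $Q$, such that $\pi\iota$ is the identity and $\iota$ is null-homotopic in $Q$.
\end{prop}

All choices below are made equivariantly.

\subsection{Sectors and cones}

\begin{lemm}\label{lem:cut}
For each $y\in X$ there are $\rho>0$ and a finite set of regular directions, invariant under the stabilizer of $y$, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item These directions cut $\Sigma_y$ into trees of intrinsic diameter less than $\delta$, each with at most one branch point.
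\item Each cutting direction is tangent to exactly one geodesic of length $\rho$ from $y$.
\item If $0<d(y,z)\le\rho$, and $\theta_y(z)$ is a cutting direction or lies in a piece without a branch point, then $z\in M$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $D$ be the complement of very small open neighborhoods of the branch points. Take $\rho<r_y$ small and as in \ref{S4}. It suffices to show that (b) fails for only countably many directions in $D$.

Suppose that $z\ne z'$ are at distance $\rho$ from $y$ and have the same direction in $D$. Write $z_r$ for the point of $[yz]$ at distance $r$ from $y$. The ratio $d(z_r,z'_r)/r$ is uniformly small for $r\le\rho$, and it tends to zero with $r$. By \ref{S4}, the points $z_r,z'_r$ bound an arc $J_r$ of the sphere of radius $r$, of diameter comparable to their distance, and this arc varies continuously with $r$.

Let $m\in J_\rho$. As $r$ decreases, $m_r$ could leave $J_r$ only through an endpoint. But once two geodesics to $y$ meet, they coincide. So $m_r\in J_r$ for all $r$, and $\theta_y(m)=\theta_y(z)$. Thus the fiber of $\theta_y$ over an exceptional direction contains an arc of the sphere of radius $\rho$. This sphere is a finite graph, which contains only countably many disjoint arcs.
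\end{proof}

For a closed piece $A$ of $\Sigma_y$, the \emph{sector} over $A$ is
\[H_A=\{y\}\cup\{z: 0<d(y,z)\le\rho,\ \theta_y(z)\in A\}.\]
We may decrease $\rho$ at will. The \emph{sides} of the sector are the geodesics in the cutting directions of $A$. They form its frontier in $B(y,\rho)$ and, apart from $y$, they lie in $M$. We call the sector a \emph{horn} if $A$ contains a branch point. Near $y$, the set $S\setminus\{y\}$ lies in the interiors of the horns.

Near an inner point, a side separates the surface $M$ into two half-disks, and exactly one of them lies in $H_A$. Indeed, $\theta_y$ omits the cutting direction on each half-disk. It takes values on both sides of that direction, because by (b) geodesics in nearby directions converge to the side.

We truncate a sector by a function $f$ of one of two kinds. Either $f=d(y,\cdot)$, or the sector is a horn and $f=d(x,\cdot)$ with $y\in B_x^*$. By Lemma~\ref{lem:steep}, after decreasing $\rho$, the function $f$ is steep along all geodesics from $y$ in $H_A$, with the same sign. Let $s$ be close to $f(y)$ and on the corresponding side of it. The part of $H_A$ between the levels $f(y)$ and $s$ is a \emph{cone} with \emph{apex} $y$ and \emph{base} $T=H_A\cap f^{-1}(s)$. It is the geodesic cone from $y$ over $T$.

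\begin{lemm}\label{lem:tree}
If $s$ is sufficiently close to $f(y)$, then $T$ is a finite tree, and the endpoints of the sides are leaves of $T$.
\end{lemm}

\begin{proof}
The frontier of $T$ in the finite graph $f^{-1}(s)$ consists of the endpoints of the sides. So $T$ is a finite graph. By \ref{S3} and steepness, the level set crosses each side, so these endpoints have degree one in $T$. The map $\theta_y\colon T\to A$ is surjective.

Suppose first that $f=d(y,\cdot)$, and truncate all sectors at the level $s$. By \ref{S2}, $\theta_y$ is a homotopy equivalence from $f^{-1}(s)$ to $\Sigma_y$. It maps each base into a tree, so each base is a nonempty forest. The bases are glued at the endpoints of the sides in the same pattern as the pieces of $\Sigma_y$. Equality of Euler characteristics now shows that each base is connected.

In the other case, $T$ lies in a contractible ball of the level set by \ref{S2}, so it is a forest. Two points of $T$ with the same direction are at distance $o(|s-f(y)|)$. By \ref{S2} they are joined by an arc of the level set whose diameter is of the same order. This arc contains at most one endpoint of a side, so it cannot leave $T$ and return. Hence distinct components of $T$ have disjoint images in $A$. Since $A$ is connected, so is $T$.
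\end{proof}

We will need no other information about the inside of a cone.

\subsection{Covering the singular set}

\begin{lemm}\label{lem:cover}
There is an invariant family of cones, with finitely many orbits and with disjoint interiors, whose union is a neighborhood of $S$. Two of the cones meet only along their sides and bases. Each point $z\in S$ is of one of three types:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $z$ is an apex, and the cones containing $z$ are truncations of the sectors at $z$, one for each sector;
\item $z$ is an interior point of a truncated horn;
\item $z$ lies in exactly two cones. These are truncated horns on opposite sides of a common level set, and each of their bases contains a neighborhood of $z$ in that level set.
\end{enumerate}
Every vertex of $\Gamma$ is of type \textup{(i)}.
\end{lemm}

\begin{proof}
Choose points $x_1,\dots,x_m$ and radii $r_j<r_{x_j}$ such that the translates of the balls $B(x_j,r_j)$ cover $S$, and distinct points of $Gx_j$ are more than $3r_j$ apart. Put $f_j=d(Gx_j,\cdot)$ and
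\[O_j=\{f_j<r_j\}\setminus\bigcup_{i<j}\{f_i\le r_i\}.\]
These open sets are invariant and disjoint. Let $W$ consist of the vertices of $\Gamma$ and the points of $S$ on the sets $\{f_j=r_j\}$. It has finitely many orbits by \ref{S1}, and $S\setminus W\subset\bigcup O_j$. By Lemma~\ref{lem:steep}, a sufficiently short horn at a point $y\in S$ lies, apart from $y$, in a single $O_j$. We then call it a \emph{$j$-horn}.

Fix $j$. For $t\in[0,r_j]$, the set $S_t=S\cap\overline{O_j}\cap f_j^{-1}(t)$ has finitely many orbits. There is $\eta(t)>0$ such that the following hold whenever $s\in[0,r_j]$ and $0<|s-t|<\eta(t)$.
\begin{itemize}
\item The level $s$ contains no point of $W\cap\overline{O_j}$.
\item The $j$-horns at points of $S_t$ that head toward the level $s$ can be truncated there as in Lemma~\ref{lem:tree}. The resulting cones are disjoint except for common apexes.
\item These cones contain every point of $S\cap\overline{O_j}$ whose level is between $t$ and $s$ and different from $t$.
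\end{itemize}
To see the last assertion, take points of $S\cap\overline{O_j}$ whose levels tend to $t$ but differ from $t$. Modulo $G$, a subsequence converges to some $y\in S_t$. Eventually these points lie in $O_j$ and in horns at $y$, which must be $j$-horns.

Choose a minimal finite cover of $[0,r_j]$ by intervals $(t-\eta(t),t+\eta(t))$, with centers $t_0<\dots<t_k$. By decreasing $\eta$ we may assume that $t_0=0$ and $t_k=r_j$. Every level of a point of $W\cap\overline{O_j}$ is among the centers. Consecutive intervals overlap, so we can choose $s_i\in(t_{i-1},t_i)$ that lies in both of them. Truncate each $j$-horn at a point of $S_{t_i}$ at the level $s_i$ or $s_{i+1}$, according to its direction.

Do this for every $j$, and let $V$ be the union of $W$ and all the sets $S_{t_i}$. Every horn at a point of $V$ has now been truncated. Two of the resulting cones meet only at a common apex, or along their bases at a common level $s_i$. Points of $S\setminus V$ are of type (iii) if they lie at such a level, and of type (ii) otherwise. No point of $V$ lies in a cone with a different apex. Finally, truncate the remaining sectors at each $y\in V$ by a sphere about $y$, so small that they miss all cones with other apexes and all the earlier bases.
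\end{proof}

\subsection{Triangulating the rest}

Give the union of the bases a graph structure in which the endpoints of sides and the points of $S$ are vertices. An edge belongs either to two bases, from opposite sides of its level set, or to only one. In the latter case we call it \emph{free}. By Lemma~\ref{lem:cover}, closed free edges lie in $M$.

Free edges need not be geodesics, so we cover them as follows. Subdivide them finely, so that $G$ inverts no edge. In a chart given by \ref{S3}, a free edge is a horizontal segment. On the side away from its cone, choose the point that forms with it an isosceles triangle with base angles $\pi/4$. Join this point by geodesics to the two ends of the edge. We call the enclosed disk a \emph{tent} and the new point its \emph{tip}.

The two geodesics have nearly constant velocity in the chart. Any other cone that meets a free edge does so at an endpoint, and lies there beyond a nearly vertical side. Hence, for a fine enough subdivision, the tents and cones have disjoint interiors. The tents can be chosen equivariantly, because an isometry of finite order that fixes a free edge and preserves its cone is the identity in the chart.

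Let $R$ be the closure of the complement of all cones and tents. It lies in $M$, and its frontier is a geodesic graph.

\begin{lemm}\label{lem:rest}
The set $R$ is an invariant, locally finite union of closed disks of diameter at most one, with disjoint interiors, each bounded by a geodesic triangle.
\end{lemm}

As in \cite{CHRT,CR}, a vertex of one triangle may lie inside a side of another.

\begin{proof}
Each $z\in R$ is the center of a small closed ball $D_z\subset M$ that is a convex disk and meets none of its translates with other centers. Inside it choose a polygonal neighborhood $N_z$ of $z$ that is invariant under the stabilizer. Select a locally finite cover of $R$ by the translates of $N_{z_1},N_{z_2},\dots$.

For each $k$, consider the segments in which $D_{z_k}$ meets the frontiers of $R$, of $N_{z_k}$, and of the translates of the $N_{z_i}$ with $i<k$. Extend these finitely many segments to chords of $D_{z_k}$, and add their images under the stabilizer. A geodesic cross-cut divides a convex disk into two convex disks, so the chords divide $D_{z_k}$ into finitely many convex disks. Keep those that lie in $R\cap N_{z_k}$ and do not overlap a translate of an earlier $N_{z_i}$. Together with their translates, these divide $R$ into convex polygons.

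The stabilizer of each polygon is a finite group acting on a disk, so it fixes an interior point. Join this point by geodesics to the vertices. These geodesics do not cross, although they may share segments with each other or with the boundary. The closures of the complementary regions are the required triangles.
\end{proof}

We refer to the cones, the tents and the triangles of $R$ as \emph{cells}. The \emph{frame} of a cone is the union of its base and its sides. The frame of any other cell is its boundary. Distinct cells meet only along their frames.

\subsection{The model complex}

To a cone with apex $y$ we assign one comparison triangle for the triple $(y,w,w')$ for each edge $ww'$ of its base $T$. We glue these triangles to form the abstract cone over the tree $T$. To a tent or a triangle of $R$ we assign the comparison triangle of its three vertices. None of these triangles is degenerate. For a cone, this holds because $w$ and $w'$ lie on the same level of a steep function and make a small angle at $y$. The model of each cell is a finite contractible complex.

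Glue the models as the frames are glued in $X$. Geodesic parts of frames are matched by arclength. An edge $ww'$ of a base belongs to exactly two cells, and in both models it is a whole side of length $d(w,w')$. After an invariant subdivision we obtain a $\kappa$-complex $Q$ on which $G$ acts.

\begin{lemm}\label{lem:link}
The complex $Q$ satisfies the link condition.
\end{lemm}

\begin{proof}
It suffices to consider the vertices of the comparison triangles. There are three cases.

\emph{1. The apex $y$ of a cone.} The link consists of one tree $T$ for each piece $A$ of $\Sigma_y$. The trees are glued at the endpoints of sides in the same pattern as the pieces. Send each vertex $w$ of $T$ to $\theta_y(w)$, and each edge to a shortest path in $A$. This defines a homotopy equivalence from the link to $\Sigma_y$. It does not increase lengths, since angles are at most comparison angles. An embedded cycle therefore maps to an essential loop, and so has length at least $2\pi$.

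\emph{2. A vertex $w\in S$ of type \textup{(iii)}.} Let $y^-$ and $y^+$ be the apexes of the two cones, lying below and above the common level $\{f=s\}$. An embedded cycle in the link corresponds to a quadrilateral $y^-w'y^+w''$, where $w'$ and $w''$ are distinct neighbors of $w$ in the level set. By Lemma~\ref{lem:angle}, it is enough to show that this quadrilateral is essential in $X\setminus\{w\}$.

Cone the arc $w'ww''$ geodesically to $y^-$ and to $y^+$. This gives a singular disk bounded by the quadrilateral, in which only the center maps to $w$. So the quadrilateral is homotopic in $X\setminus\{w\}$ to a loop in an arbitrarily small punctured ball $B^*$ about $w$. This loop consists of a path in $\{f\ge s\}$ and a path in $\{f\le s\}$, both joining the edge $ww'$ to the edge $ww''$.

The set $B^*\cap\{f=s\}$ is a disjoint union of relatively closed parts of the edges at $w$. Choose a continuous $h\colon B^*\to[0,\pi]$ that equals $0$ on the edge $ww'$ and $\pi$ on the other edges. The map equal to $e^{ih}$ where $f\ge s$ and to $e^{-ih}$ where $f\le s$ is continuous on $B^*$, and it has degree $\pm1$ on our loop. Since the inclusion of $B^*$ in $X\setminus\{w\}$ is a homotopy equivalence, the quadrilateral is essential.

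\emph{3. A vertex $w\in M$.} The frames divide a small disk about $w$ into finitely many wedges, one for each cell at $w$. The link is a circle that passes through the models of these cells in the same cyclic order.

If $w$ is an inner point of a geodesic side of a cell, that cell contributes the angle $\pi$. The others contribute at least $\pi$, by the triangle inequality for angles and angle comparison.

Otherwise $w$ is a vertex of every comparison triangle containing it. Map these triangles into their cells, by geodesic coning in the case of a cone and by homeomorphisms in the other cases. We obtain a singular disk in which only the center maps to $w$. A small circle about the center passes through the wedges in cyclic order, so it winds once around $w$. Hence the boundary of the singular disk is essential in $X\setminus\{w\}$. This boundary is the geodesic polygon on the neighbors of $w$, except that it includes the free edge when $w$ is the tip of a tent. In the chart, that edge is homotopic to its geodesic chord away from $w$. So Lemma~\ref{lem:angle} applies.
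\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
Map each side of each comparison triangle isometrically to the geodesic between the corresponding points of $X$. These maps agree with the gluing. By Reshetnyak's majorization theorem they extend to a short map $\varphi$ on each triangle. To make $\varphi$ equivariant under the finite stabilizer of the triangle, replace $\varphi(p)$ by the barycenter of the points $g^{-1}\varphi(gp)$. This preserves the boundary values and shortness \cite{Stu}. Doing so on one triangle in each orbit gives an equivariant short map $\pi\colon Q\to X$. The cells are locally finite and of bounded size, so $\pi$ is proper and $Q$ is complete. By Lemma~\ref{lem:link}, $Q$ is locally $\CAT(\kappa)$.

Since $\Gamma\subset S$, the points of types (i) and (iii) divide each edge of $\Gamma$ into finitely many segments, each with its interior inside a truncated horn. By Lemma~\ref{lem:steep}, the truncating function is strictly monotone along such a segment. The segment therefore joins the apex to a vertex of the base. Let $\iota$ map it isometrically to the corresponding edge of the model cone. Then $\iota$ is equivariant and $\pi\iota$ is the identity.

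Finally, map the union of the frames to its copy in $Q$. Since the model of each cell is an absolute retract, this extends to a continuous map $\psi\colon X\to Q$ taking each cell to its model. On each of the segments above, $\psi$ and $\iota$ are paths with the same endpoints in a contractible model. So $\iota$ is homotopic to $\psi|_\Gamma$, which is null-homotopic because $X$ is contractible.
\end{proof}

\section{Two-dimensional spaces are majorized by complexes}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:major}]
Apply Proposition~\ref{prop:model} to the space $\widehat X$ of Proposition~\ref{prop:reduce}. Let $\widetilde Q$ be the universal cover of the component of $Q$ containing $\iota(\Gamma)$. It is a $\CAT(\kappa)$ $\kappa$-complex. Since $\iota$ is null-homotopic, it lifts to $\widetilde Q$, and the action of $G$ has a unique lift for which the lifted embedding is equivariant. The composition $\widetilde Q\to Q\to\widehat X\to X$ is equivariant, short, and the identity on $\Gamma$. In particular, $G$ acts properly on $\widetilde Q$.

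It remains to achieve cocompactness and (c). Form $Z=Z(\Gamma,\widetilde Q)$ as in Section~\ref{sec:reduction}. By Lemma~\ref{lem:fill}(c), after subdivision $Z$ is a simply connected cocompact $G$-complex, and its map to $\widetilde Q$ takes simplices isometrically to simplices.

We now use a finite tower. Let $P_0$ be the image of $Z$. Given $P_k$, lift the map from $Z$, together with the action, to the universal cover of $P_k$, and let $P_{k+1}$ be the image of the lift. Each $P_k$ is cocompact and satisfies the link condition. The natural map $P_{k+1}\to P_k$ is surjective. If it is also injective, then the universal covering of $P_k$ has a section, so $P_k$ is simply connected. If it is not, then two simplices of $Z$ with the same image in $P_k$ have different images in $P_{k+1}$. By properness, only finitely many orbits of pairs of simplices of $Z$ are identified in $P_0$. Hence some $P=P_k$ is simply connected.

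By the Cartan--Hadamard theorem, $P$ is $\CAT(\kappa)$. We have equivariant short maps $Z\to P\to X$ whose composition is the identity on $\Gamma$. This gives (a), (b) and properness of the action. The first map is surjective, and every point of $Z$ is within distance $\ell$ of $\Gamma$, which gives (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:group}]
Fix a point $x$ and a finite generating set of $G$. Let $\Gamma$ be the union of the translates of the segments from $x$ to its images under the generators. It is a connected geodesic graph on which $G$ acts properly and cocompactly. Thus, in its length metric, it is quasi-isometric to $G$. Since $G$ is finitely presented, $\pi_1(\Gamma)$ is normally generated by loops of bounded length; see \cite[Chapter I.8]{BH}. Now apply Theorem~\ref{thm:major}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
The group $G=\pi_1(X)$ acts freely and properly on the universal cover $\widetilde X$, which is $\CAT(\kappa)$. Fix $\eta>0$ and a finite $\eta$-dense set $V_0\subset X$. Join each pair of its points by a shortest path, and subdivide these paths into segments of length at most $\eta$. Let $V\subset\widetilde X$ be the preimage of $V_0$ and of the subdivision points. Let $\Gamma$ be the union of all segments of length at most $3\eta$ with endpoints in $V$.

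Each point of $\Gamma$ is joined to $V$ by a path in $\Gamma$ of length at most $2\eta$. Two points of $V$ at distance at most $k\eta$, with $k$ an integer, are joined by a chain of at most $k$ of the defining segments. So $\Gamma$ is connected, and any two of its points at distance at most $3\eta$ are joined in $\Gamma$ by a path of length at most $25\eta$.

Given a loop in $\Gamma$, triangulate a null-homotopy in $\widetilde X$ so finely that adjacent vertices are within $\eta$ of each other and boundary edges have length at most $\eta$. Move the interior vertices to nearest points of $V$, and replace the interior edges by the paths just described. This shows that $\pi_1(\Gamma)$ is normally generated by loops of length at most $75\eta$.

Theorem~\ref{thm:major} gives a $\CAT(\kappa)$ $\kappa$-complex $\widetilde P$ and an equivariant short map $\widetilde P\to\widetilde X$. The action on $\widetilde P$ is free, so after subdivision $P=\widetilde P/G$ is a finite, locally $\CAT(\kappa)$ $\kappa$-complex. The induced short map $\pi\colon P\to X$ is an isomorphism on fundamental groups. Both spaces are aspherical absolute neighborhood retracts, so $\pi$ is a homotopy equivalence.

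The complex $P$ contains a copy of $V_0$ on which $\pi$ is the identity, so the image of $\pi$ is $\eta$-dense. It also contains the chosen shortest paths, with their lengths, so $\pi$ preserves distances on $V_0$. Every point of $P$ is within $75\eta+2\eta+\eta=78\eta$ of $V_0$. Therefore
\[d(p,q)\le d(\pi(p),\pi(q))+312\,\eta\qquad\text{for all }p,q\in P.\]
Taking $\eta=\varepsilon/312$ finishes the proof.
\end{proof}

\end{document}
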